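\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Ss}{{\mathbb S}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Isolated singularities beyond the Sobolev exponent]{Isolated singularities for semilinear elliptic equations with a log-type nonlinearity beyond the Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the isolated singularities of nonnegative solutions to
\[
-\Delta u=u^\alpha|\log u|^\beta\quad\text{in }B_1\setminus\{0\}\subset\R^n,\qquad n\ge3,
\]
for $\frac{n}{n-2}<\alpha<\frac{n+1}{n-3}$ and $\beta\in\R$, with $(\alpha,\beta)\neq(\frac{n+2}{n-2},0)$. Every solution that is unbounded near the origin satisfies
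\[
u(x)=(A+o(1))|x|^{-\frac{2}{\alpha-1}}\Big(\log\frac1{|x|}\Big)^{-\frac{\beta}{\alpha-1}}\quad\text{as }x\to0,
\]
with an explicit constant $A$. Ghergu, Kim and Shahgholian proved this for $\alpha<\frac{n+2}{n-2}$. We assume no growth, energy or symmetry condition on $u$. In particular, for $\beta=0$ we remove the a priori bound from the supercritical theorem of Bidaut-V\'eron and V\'eron in this range. The exponent $\frac{n+1}{n-3}$ is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $B_1$ be the unit ball of $\R^n$, $n\ge3$. We consider nonnegative functions $u\in C^2(B_1\setminus\{0\})$ that satisfy
\begin{equation}\label{eq:main}
-\Delta u=u^\alpha|\log u|^\beta\quad\text{in }B_1\setminus\{0\}
\end{equation}
at every point. The singularity is called \emph{removable} if $u$ is bounded near the origin; otherwise $u$ is called \emph{singular}. We write
\[
p_S=\frac{n+2}{n-2},\qquad p_*=\frac{n+1}{n-3}\quad(p_*=\infty\text{ if }n=3).
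\]

For $\frac n{n-2}<\alpha<p_S$, singular solutions were described by Gidas and Spruck \cite{GS} when $\beta=0$, and by Ghergu, Kim and Shahgholian \cite{GKS} for all $\beta$. For $\alpha>p_S$ and $\beta=0$, Bidaut-V\'eron and V\'eron \cite{BVV} determined the behavior of the solutions that obey the a priori bound
\begin{equation}\label{eq:apriori}
u(x)\le C|x|^{-\frac2{\alpha-1}}\quad\text{near the origin},
\end{equation}
and showed that the limiting profile is radial if $\alpha<p_*$. The same bound is assumed in the recent supercritical theorem of Xu and Yang \cite{XY} for a related equation. Our purpose is to pass the Sobolev exponent without any such hypothesis.

\begin{theorem}\label{th1}
Assume that either
\[
\frac n{n-2}<\alpha<p_*,\quad\beta\in\R,\quad(\alpha,\beta)\ne(p_S,0),
\]
or $n\ge4$, $\alpha=p_*$ and $\beta<0$. Then every nonnegative solution $u$ of \eqref{eq:main} satisfies one of the following:
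\begin{enumerate}[(i)]
\item the singularity at the origin is removable;
\item as $x\to0$,
\begin{equation}\label{eq:profile}
u(x)=(A+o(1))|x|^{-\frac2{\alpha-1}}\Big(\log\frac1{|x|}\Big)^{-\frac\beta{\alpha-1}},
\end{equation}
where
\begin{equation}\label{eq:A}
A=\Big[\Big(\frac2{\alpha-1}\Big)^{1-\beta}\Big(n-2-\frac2{\alpha-1}\Big)\Big]^{\frac1{\alpha-1}}.
\end{equation}
\end{enumerate}
\end{theorem}

For $\beta=0$ and $p_S<\alpha<p_*$, the theorem shows that \eqref{eq:apriori} always holds. To our knowledge this is new. In dimension three it covers every supercritical power.

The conclusion fails at both of the pairs $(p_S,0)$ and $(p_*,0)$. At $(p_S,0)$ there are the Fowler solutions, for which $|x|^{\frac{n-2}2}u$ oscillates periodically in $\log|x|$; see \cite{CGS,KMPS}. Theorem \ref{th1} says that any nonzero power of the logarithm suppresses these oscillations. At $(p_*,0)$, with $n\ge4$, direct differentiation shows that
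\[
u(x)=A\,(|x|\cosh a+x_n\sinh a)^{-\frac{n-3}2}
\]
is a solution for every $a\in\R$, and it violates \eqref{eq:profile} if $a\ne0$. Nonradial homogeneous solutions for a range of $\alpha>p_*$ were found by Dancer, Guo and Wei \cite{DGW}. We make no claim for $\alpha>p_*$, or for $\alpha=p_*$ and $\beta>0$.

Theorem \ref{th1} will follow from a result for the equation
\begin{equation}\label{eq:f}
-\Delta u=f(u)\quad\text{in }B_1\setminus\{0\}.
\end{equation}
Here $f:[0,\infty)\to[0,\infty)$ is continuous, and is positive and $C^1$ for large arguments. We assume:
\begin{enumerate}
\item[(f1)] $sf'(s)/f(s)\to\alpha\in(\frac n{n-2},\infty)$ as $s\to\infty$;
\item[(f2)] if $n\ge4$, then $f(s)=o(s^{p_*})$ as $s\to\infty$;
\item[(f3)] if $\alpha=p_S$, then $f(s)=s^{\alpha}(\log s)^\beta$ for large $s$, with $\beta\ne0$.
\end{enumerate}

\begin{theorem}\label{th2}
Assume \textup{(f1)--(f3)}, and let $u\in C^2(B_1\setminus\{0\})$ be a nonnegative solution of \eqref{eq:f}. Then either $u$ is bounded near the origin, or $u(x)\to\infty$ and
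\begin{equation}\label{eq:limit}
|x|^2\,\frac{f(u(x))}{u(x)}\to\frac2{\alpha-1}\Big(n-2-\frac2{\alpha-1}\Big)\quad\text{as }x\to0.
\end{equation}
\end{theorem}

For $\alpha\ne p_S$ this includes the products of iterated logarithms that were proposed in \cite{GKS}.

The proof in \cite{GKS} starts from the asymptotic symmetry theorem of Caffarelli, Gidas and Spruck \cite{CGS}, which requires $s^{-p_S}f(s)$ to be nonincreasing for large $s$; see \cite{Li,DY} for further results on asymptotic symmetry. Upper bounds for regularly varying $f$ of subcritical index were obtained by Souplet \cite{S} through rescaling and a Liouville theorem. Neither approach applies when $\alpha>p_S$, or when $\alpha=p_S$ and $\beta>0$.

Instead, we slice the superlevel sets of $u$ into parallel segments and use the sign of the Newtonian attraction between two segments. This sign is known from continuous Steiner symmetrization \cite{B,CHVY}. Its use for Lane--Emden problems comes from OpenAI's proof of the Lane--Emden conjecture \cite{O}. Guo, Hu, Peng and Yuan \cite{GHPY} turned the midpoint term of that comparison into a measure of asymmetry for entire solutions of the critical system. Related work on critical singular solutions includes \cite{HJZZ} for the system in $\R^n\setminus\{0\}$, and \cite{Y}, where continuous Steiner symmetrization is applied to the $p$-Laplace equation. We also use the doubling argument of \cite{PQS}, and a selection of blow-up points in the spirit of Schoen and of Y.~Y.~Li \cite{YLi}.

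The new point is Lemma \ref{lem:force}. If the segments are divided into two groups according to the side of a hyperplane on which their midpoints lie, then the attraction between the groups is bounded, uniformly in the hyperplane and however singular $u$ may be. For the pure power, two separate concentrations of $u$ at distance $r$ would attract each other with a force of order $r^{n-3-\frac4{\alpha-1}}$. This is unbounded as $r\to0$ exactly when $\alpha<p_*$. The Pohozaev identity shows that a concentration cannot be too light for this argument to detect it. The upper bound and the asymptotic symmetry both follow, and the profile is then found from an ordinary differential equation, as in \cite{GKS}.

Below, $c,C,N$ denote positive constants that depend only on $n$, $f$ and $u$. Centers of balls are taken close to the origin and radii are taken small, with a threshold that has the same dependence and is reduced finitely many times. We put
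\[
\lambda(r)=1\ \text{ if }\alpha\ne p_S,\qquad\lambda(r)=\log\frac1r\ \text{ if }\alpha=p_S,
\]
and write $X\succeq_rY$, or $Y\preceq_rX$, if $X\ge c\lambda(r)^{-N}Y$. For $\alpha\ne p_S$ this simply means $X\ge cY$.

\section{Pointwise Bounds for a Singular Solution}\label{sec:bounds}

Assume (f1)--(f3), and let $u$ be a nonnegative solution of \eqref{eq:f} that is unbounded near the origin. Set
\[
\theta=\frac2{\alpha-1}\in(0,n-2),\qquad b=\theta(n-2-\theta),\qquad
\e=\min\Big\{\frac\theta7,\frac{n-2-\theta}7,\frac1\alpha\Big\},
\]
\[
V(s)=\frac{f(s)}s,\qquad F(s)=\int_0^sf,\qquad G(s)=\frac{n-2}2sf(s)-nF(s).
\]
If $\alpha\ne p_S$, then $G(s)/(sf(s))\to\frac{n-2}2-\frac n{\alpha+1}\neq0$. If $\alpha=p_S$, then $G'(s)=\frac{n-2}2\beta f(s)/\log s$ for large $s$. We can therefore fix $s_0\ge3$ such that, for $s\ge s_0$,
\[
1<\frac{sf'(s)}{f(s)}\le\alpha+1,\qquad\Big|\frac{2V(s)}{sV'(s)}-\theta\Big|\le\e,
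\]
$G$ has a constant sign, and
\begin{equation}\label{eq:G}
|G(s)|\ge c\,sf(s)\ \text{ if }\alpha\ne p_S,\qquad|G(s)|\ge c\,\frac{sf(s)}{\log s}\ \text{ if }\alpha=p_S.
\end{equation}

For $0<r\le r_1:=V(s_0)^{-1/2}$, define $U(r)\ge s_0$ by $V(U(r))=r^{-2}$. Then $-rU'/U\to\theta$ as $r\to0$, and
\begin{equation}\label{eq:U}
(r/\rho)^{\theta-\e}\le\frac{U(\rho)}{U(r)}\le(r/\rho)^{\theta+\e}\quad\text{for }0<\rho\le r\le r_1.
\end{equation}
We shall use the quantities
\[
\cE(r)=r^{n-2}U(r)^2,\qquad\delta(r)=r^{3-n}U(r)^{-2}.
\]
If $n\ge4$, then $\delta=(f(U)/U^{p_*})^{\frac{n-3}2}$. If $\alpha<p_*$, then $\delta(r)$ is bounded by a positive power of $r$; in particular $\delta(r)=r^{1+o(1)}$ if $\alpha=p_S$. By (f2), in all cases
\begin{equation}\label{eq:delta}
\lambda(r)^N\delta(r)\to0\quad\text{as }r\to0,\text{ for every }N.
\end{equation}

Since $u$ is nonnegative and superharmonic in the punctured ball, it extends to a superharmonic function in $B_1$, and $u\ge c$ in $B_{3/4}$. Moreover, $f(u)\in L^1_{loc}(B_1)$ and $-\Delta u=f(u)+a_0\delta_0$ in $B_1$, where $a_0\ge0$ and $\delta_0$ is the Dirac mass; see \cite{BL}. Put
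\[
\ell(x,r)=\inf_{B_r(x)\setminus\{0\}}u,\qquad\omega(x,r)=\frac{\ell(x,r)}{U(r)}.
\]
If $0\notin\p B_r(x)$, then $\ell(x,r)=\min_{\p B_r(x)}u$, and this is continuous in $r$.

\begin{lemma}\label{lem:mean}
We have $a_0=0$,
\begin{equation}\label{eq:mean}
\fint_{B_r(x)}u\le2^n\ell(x,r)\le CU(r),
\end{equation}
and
\begin{equation}\label{eq:spread}
\ell(x,r)\ge2^{-n}(\rho/r)^n\ell(z,\rho)\quad\text{whenever }B_\rho(z)\subset B_r(x).
\end{equation}
\end{lemma}

\begin{proof}
For $y\in B_r(x)$ we have $\fint_{B_r(x)}u\le2^n\fint_{B_{2r}(y)}u\le2^nu(y)$. This gives the first inequality in \eqref{eq:mean}, and also \eqref{eq:spread}. If $\ell=\ell(x,r)\ge s_0$, then $-\Delta u\ge V(\ell)u$ in a ball of radius $r/3$ whose closure avoids the origin. Comparison with the first Dirichlet eigenvalue gives $V(\ell)\le Cr^{-2}$, so $\ell\le CU(r)$ by \eqref{eq:U}. Finally, $a_0>0$ would imply $\ell(0,r)\ge cr^{2-n}$, which is impossible because $\theta+\e<n-2$.
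\end{proof}

Fix $M>s_0$ such that $u<M$ for $\frac12\le|x|\le\frac34$. On the set
\[
\Omega=\{(x,\tau):0<|x|<\tfrac12,\ M<\tau<u(x)\}
\]
consider the finite measure $d\nu=f'(\tau)\,d\tau\,dx$. Given $e\in\Ss^{n-1}$, we disregard the null set of points $x\in\R e$. For $(x,\tau)\in\Omega$, let $I_e(x,\tau)$ be the component containing $x$ of
\[
(x+\R e)\cap B_{1/2}\cap\{u>\tau\}.
\]
It is an open segment, and $u=\tau$ at both of its endpoints. Let $m_e(x,\tau)$ be the scalar product of its midpoint with $e$. The distances from $x$ to the two endpoints are lower semicontinuous in $(x,\tau)$, so $m_e$ is a Borel function.

\begin{lemma}\label{lem:force}
Let $e\in\Ss^{n-1}$ and $a>0$, and let $E_1,E_2\subset\Omega$ be measurable. Suppose that
\[
\inf_{E_1}m_e-\sup_{E_2}m_e\ge a,
\]
and that the segments $I_e(x,\tau)$ with $(x,\tau)\in E_1\cup E_2$ all lie in one ball of radius $R$. Then
\[
\nu(E_1)\,\nu(E_2)\le\frac{CR^n}a.
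\]
\end{lemma}

\begin{proof}
Enlarging $E_1$ and $E_2$, we may assume that each consists of whole segments: take all segments in the given ball with $m_e\ge\inf_{E_1}m_e$, and all those with $m_e\le\sup_{E_2}m_e$. Choose $s\ne0$ strictly between these two numbers. After replacing $e$ by $-e$ and exchanging the sets if necessary, we have $s>0$.

Let $g=f(u)-f(M)$ in $B_{1/2}\cap\{u>M\}$, and $g=0$ elsewhere. Then $g\in L^1(\R^n)$, and $f(u)-g$ is bounded in $B_{3/4}$. Hence, with $\Gamma$ the fundamental solution of $-\Delta$,
\[
u=\Gamma*g+h,\qquad h\in C^1(\overline{B_{1/2}}).
\]
In particular $\nabla u\in L^1(B_{1/2})$. Write $g=g_++g_-$, where, on $B_{1/2}\cap\{u>M\}$,
\[
g_+(x)=\int_M^{u(x)}f'(\tau)\,\mathbf 1_{\{m_e(x,\tau)>s\}}\,d\tau,
\]
and $g_+=0$ elsewhere. If $m_e(x,\tau)>s$, one endpoint of $I_e(x,\tau)$ lies outside $B_s$, and so $\tau\le\max_{s\le|y|\le1/2}u(y)$. Thus $g_+$ is bounded. The bound depends on $s$, but it serves only to make all the integrals below absolutely convergent.

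The integral of $\p_eu$ over each segment vanishes, so $\int g_+\p_eu=0$ by Fubini's theorem. The kernel
\[
\cK(z)=-\p_e\Gamma(z)=\frac{z\cdot e}{|\Ss^{n-1}||z|^n}
\]
is odd, so $\int g_+(\cK*g_+)=0$ as well. Consequently
\begin{equation}\label{eq:force}
\iint g_+(x)g_-(y)\cK(x-y)\,dx\,dy=\int g_+\p_eh\le\|g\|_{L^1}\|\nabla h\|_{L^\infty(B_{1/2})}.
\end{equation}
The right-hand side is independent of $e$ and $s$.

Use coordinates $x=(x',t)\in e^\perp\times\R$. The left-hand side of \eqref{eq:force} is the integral, with respect to $f'(\tau)f'(\tau')\,d\tau\,d\tau'\,dx'\,dy'$, of the sum of the terms
\[
\mathcal F(I,J)=\int_I\int_J\cK(x'-y',t-t')\,dt'\,dt.
\]
Here $I$ runs over the segments at level $\tau$ above $x'$ with midpoint $m_I>s$, and $J$ runs over those at level $\tau'$ above $y'$ with midpoint $m_J\le s$. Put $m=m_I-m_J>0$, and let $\phi$ be the convolution of the indicator functions of $I-m_I$ and $J-m_J$. It is even, nonincreasing on $[0,\infty)$, and has integral $|I||J|$. For $x'\ne y'$,
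\[
\mathcal F(I,J)=\int_0^\infty\cK(x'-y',\xi)\big(\phi(\xi-m)-\phi(\xi+m)\big)\,d\xi\ge0.
\]
If both segments lie in a ball of radius $R$, then $|(x'-y',\xi)|\le2R$ wherever $\phi(\xi-m)>0$. In that case
\[
\mathcal F(I,J)\ge\frac c{R^n}\int_0^\infty\xi\big(\phi(\xi-m)-\phi(\xi+m)\big)\,d\xi=\frac{c\,m\,|I||J|}{R^n}.
\]
Keeping only the pairs that come from $E_1$ and $E_2$, we find that the left-hand side of \eqref{eq:force} is at least $caR^{-n}\nu(E_1)\nu(E_2)$.
\end{proof}

\begin{corollary}\label{cor:two}
There is a constant $H\ge2$ such that the density
\[
\Theta(x,\sigma)=\sigma^{-n}\big|\{y\in B_{\sigma/20}(x):u(y)\ge HU(\sigma)\}\big|
\]
satisfies
\[
\Theta(x_1,\sigma)\,\Theta(x_2,\sigma)\le C\delta(\sigma),\qquad\sigma=|x_1-x_2|,
\]
for all distinct $x_1,x_2$ near the origin. One of the points may be the origin.
\end{corollary}

\begin{proof}
Call $e\in\Ss^{n-1}$ good for $y$ if each of the two segments $\{y\pm te:\frac\sigma{40}\le t\le\frac\sigma{20}\}$ contains a point where $u\le\frac12HU(\sigma)$. By \eqref{eq:mean} on $B_\sigma(y)$ and polar coordinates, the directions that are not good for $y$ have measure at most $C/H$. Let
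\[
\Sigma=\{e\in\Ss^{n-1}:e\cdot(x_1-x_2)\ge\sigma/2\},
\]
and fix $H\ge2$ with $C/H\le|\Sigma|/8$.

Let $A_i$ be the set in the definition of $\Theta(x_i,\sigma)$. We may assume $|A_i|>0$. Averaging over $\Sigma$, we find $e\in\Sigma$ such that, for both $i=1,2$, the set $A_i'$ of points of $A_i$ for which $e$ is good has measure at least $\frac34|A_i|$. Put
\[
E_i=A_i'\times\big(\tfrac12HU(\sigma),HU(\sigma)\big).
\]
The segments of $E_i$ lie in $B_{\sigma/10}(x_i)$, so Lemma \ref{lem:force} applies with $a=\sigma/4$ and $R=2\sigma$. Since $f(2s)\ge2f(s)$ for $s\ge s_0$,
\[
\nu(E_i)\ge c|A_i|f(U(\sigma))=c\,\Theta(x_i,\sigma)\,\sigma^{n-2}U(\sigma).
\]
The assertion follows.
\end{proof}

The next lemma converts lower bounds for $\omega$ into lower bounds for $\Theta$. Here and in Lemma \ref{lem:neck}, the constants in the conclusion depend on those in the hypotheses.

\begin{lemma}\label{lem:bump}
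Fix $C_0\ge1$ and let $r_-\ge0$. Suppose that $\omega(x,r)\succeq_r1$ for all positive $r\in[r_-,\sigma/40]$. If $r_->0$, suppose also that $\ell(x,r_-)\ge C_0U(\sigma)$. Then there is $r\le\sigma/40$ with $r\succeq_\sigma\sigma$ and $\ell(x,r)\ge C_0U(\sigma)$. In particular, if $C_0=H$, then $\Theta(x,\sigma)\succeq_\sigma1$.
\end{lemma}

\begin{proof}
Write the hypothesis as $\omega(x,r)\ge c_0\lambda(r)^{-N_0}$, and take
\[
r=\Lambda^{-1}\lambda(\sigma)^{-N_0/(\theta-\e)}\sigma
\]
with a constant $\Lambda\ge40$. For small $\sigma$ we have $\lambda(r)\le2\lambda(\sigma)$. If $r\ge r_-$, then \eqref{eq:U} gives $\ell(x,r)\ge c_02^{-N_0}\Lambda^{\theta-\e}U(\sigma)$, which suffices for $\Lambda$ large. If $r<r_-$, then $\ell(x,r)\ge\ell(x,r_-)$.
\end{proof}

We measure the length scale of $u$ at a point by
\[
\mu(y)=V\big(\max\{u(y),s_0\}\big)^{-1/2},\qquad0<|y|<\tfrac12.
\]
This function is positive and continuous. We have $u\le U(\mu)$, with equality where $\mu<r_1$, and $0\le f(u)/u\le C\mu^{-2}$. By the Harnack inequality there is $\eta_0>0$ such that
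\begin{equation}\label{eq:eta0}
\omega(x,\mu(x))\ge\eta_0\quad\text{if }2\mu(x)<|x|\text{ and }\mu\ge\tfrac12\mu(x)\text{ in }B_{2\mu(x)}(x).
\end{equation}
We now fix $L\ge40$ and $K$ such that
\begin{equation}\label{eq:L}
\eta_0(L/2)^{\theta-\e}\ge H,\qquad K=100L.
\end{equation}

Call a radius $r$ \emph{regular for $x$} if the shell $\{r/2\le|y-x|\le2r\}$ does not contain the origin and $\mu\ge r/(2K)$ on it. For such a radius, the Harnack inequality and the interior gradient estimate give
\begin{equation}\label{eq:harnack}
u+r|\nabla u|\le C\ell(x,r),\qquad r^2F(u)\le C\ell(x,r)^2\quad\text{on }\p B_r(x).
\end{equation}
With $u_r$ the outer normal derivative, define
\[
P(x,r)=\int_{\p B_r(x)}\Big(ru_r^2-\frac r2|\nabla u|^2+\frac{n-2}2uu_r+rF(u)\Big)+\int_{B_r(x)\cap\{u\le s_0\}}G(u).
\]
The Pohozaev identity on an annulus whose closure avoids the origin reads
\begin{equation}\label{eq:poh}
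P(x,r)-P(x,\rho)=-\int_{(B_r(x)\setminus B_\rho(x))\cap\{u>s_0\}}G(u).
\end{equation}
The integrand has a constant sign. Writing $G^*=|G(u)|\mathbf 1_{\{u>s_0\}}$, we get in particular
\begin{equation}\label{eq:poh2}
|P(x,r)|=\int_{B_r(x)}G^*\quad\text{if }r<|x|.
\end{equation}
By \eqref{eq:harnack} and $u\ge c$,
\begin{equation}\label{eq:Pup}
|P(x,r)|\le Cr^{n-2}\ell(x,r)^2\quad\text{if $r$ is regular for $x$}.
\end{equation}
In the other direction,
\begin{equation}\label{eq:Glow}
\omega(x,r)\succeq_r1\quad\Longrightarrow\quad r^nG^*\succeq_r\cE(r)\ \text{ in }B_r(x)\setminus\{0\}.
\end{equation}
Indeed, $\ell=\ell(x,r)$ then exceeds $s_0$ for small $r$. By \eqref{eq:mean}, we have $f(\ell)\ge c\,\omega(x,r)^{\alpha+1}f(U(r))$ and $\log\ell\le C\log\frac1r$. Since the lower bounds in \eqref{eq:G} are increasing in $s$, \eqref{eq:Glow} follows.

\begin{lemma}\label{lem:neck}
There is $\eta\in(0,\eta_0]$ with the following property. Suppose that every $r\in[\rho,\sigma]$ is regular for $x$ and satisfies $\omega(x,r)\le\eta$. Then
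\begin{equation}\label{eq:barrier}
u(y)\le CU(\rho)\Big(\frac\rho{|y-x|}\Big)^{n-2-\e}+CU(\sigma)\Big(\frac\sigma{|y-x|}\Big)^{\e}\quad\text{for }\rho\le|y-x|\le\sigma.
\end{equation}
Suppose in addition that $\omega(x,\rho)\succeq_\rho1$, and that one of the following holds:
\begin{enumerate}[(a)]
\item $|P(x,r)|\ge\int_{B_r(x)}G^*$ for $r\in[\rho,\sigma]$;
\item $|P(x,r)|\ge\int_{B_\sigma(x)\setminus B_r(x)}G^*$ for $r\in[\rho,\sigma]$, and $\omega(x,\sigma)\succeq_\sigma1$.
\end{enumerate}
Then $\omega(x,r)\succeq_r1$ for all $r\in[\rho,\sigma]$.
\end{lemma}

\begin{proof}
By \eqref{eq:harnack}, $u(y)\le C\eta U(|y-x|)$ in the annulus. If $\eta$ and $\sigma$ are small, then \eqref{eq:U} yields
\[
f(u)/u\le\e(n-2-\e)|y-x|^{-2}
\]
there. The right-hand side $w$ of \eqref{eq:barrier} solves $-\Delta w=\e(n-2-\e)|y-x|^{-2}w$, and it dominates $u$ on the boundary of the annulus. Since $\operatorname{div}(w^2\nabla(u/w))\ge0$, the maximum principle proves \eqref{eq:barrier}.

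Let $T=\sigma/\rho$ and $r_*=\rho T^{\theta/(n-2)}\in[\rho,\sigma]$. By \eqref{eq:barrier} and \eqref{eq:U},
\[
\ell(x,r_*)\le CT^{2\e-\theta}U(\rho),\qquad\cE(\rho)\le T^{2\theta+2\e-n+2}\cE(\sigma).
\]
Hence \eqref{eq:Pup} and the choice of $\e$ give
\begin{equation}\label{eq:middle}
|P(x,r_*)|\le CT^{4\e-\theta}\cE(\rho)\le CT^{-\e}\min\{\cE(\rho),\cE(\sigma)\}.
\end{equation}
In case (a), \eqref{eq:Glow} implies $|P(x,r_*)|\succeq_\rho\cE(\rho)$. In case (b), either $r_*\ge\sigma/2$, so that $T\le C$, or \eqref{eq:Glow} on $B_\sigma(x)\setminus B_{\sigma/2}(x)$ implies $|P(x,r_*)|\succeq_\sigma\cE(\sigma)$. In every case \eqref{eq:middle} leads to
\[
T\le C\lambda(\rho)^N.
\]
If $\alpha=p_S$, it follows that $\lambda(\rho)\le\lambda(\sigma)+C+N\log\lambda(\rho)$. Thus $\lambda(\rho)\le C\lambda(\sigma)$ for every $\alpha$. Finally, \eqref{eq:spread} gives $\omega(x,r)\ge(2T)^{-n}\omega(x,\rho)\succeq_r1$ for $r\in[\rho,\sigma]$.
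\end{proof}

Call $x\ne0$ a \emph{peak} if
\[
L\mu(x)\le\frac{|x|}{10}\qquad\text{and}\qquad\mu\ge\frac{\mu(x)}2\ \text{ in }\overline{B_{L\mu(x)}(x)}.
\]
The doubling argument shows that
\begin{equation}\label{eq:doubling}
\begin{gathered}
\text{if }\mu(y)\le|y|/K,\text{ then there is a peak $x$ with}\\
|x-y|\le2L\mu(y)\quad\text{and}\quad\mu(x)\le\mu(y).
\end{gathered}
\end{equation}
To see this, start from $y_0=y$. As long as the second condition in the definition fails at $y_j$, choose $y_{j+1}$ with $|y_{j+1}-y_j|\le L\mu(y_j)$ and $\mu(y_{j+1})<\mu(y_j)/2$. These points stay within distance $2L\mu(y)\le|y|/50$ of $y$. There $\mu$ has a positive lower bound, so the process stops at some point $x$. It satisfies $L\mu(x)\le|y|/100\le|x|/10$.

For a peak $x$, let $d(x)$ be the largest $d\le|x|/2$ such that
\[
\mu(y)\ge|y-x|/K\quad\text{for all }y\in\overline{B_d(x)}.
\]
Then $d(x)\ge L\mu(x)$, and every $r\le d(x)/2$ is regular for $x$.

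\begin{lemma}\label{lem:peak}
Every peak $x$ near the origin satisfies
\begin{align}
\omega(x,r)&\succeq_r1\quad\text{for }\mu(x)\le r\le d(x)/2,\label{eq:peak1}\\
\Theta(x,\sigma)&\succeq_\sigma1\quad\text{for }L\mu(x)/2\le\sigma\le20\,d(x).\label{eq:peak2}
\end{align}
Moreover, $d(x)=|x|/2$.
\end{lemma}

\begin{proof}
By \eqref{eq:eta0}, there is a largest $\rho\in[\mu(x),r]$ with $\omega(x,\rho)\ge\eta$. If $\rho=r$, then \eqref{eq:peak1} holds. Otherwise it follows from \eqref{eq:poh2} and Lemma \ref{lem:neck}(a) on $[\rho,r]$. For $\sigma\ge L\mu(x)/2$, \eqref{eq:eta0}, \eqref{eq:L} and \eqref{eq:U} give $\ell(x,\mu(x))\ge HU(\sigma)$. So \eqref{eq:peak2} follows from Lemma \ref{lem:bump} with $r_-=\mu(x)$.

Suppose now that $d=d(x)<|x|/2$. By maximality there is $y\in\p B_d(x)$ with $\mu(y)=d/K\le|y|/K$. By \eqref{eq:doubling} there is a peak $x'$ with $|x'-y|\le d/50$ and $\mu(x')\le d/K$. The distance $\sigma=|x-x'|$ lies in $[0.98d,1.02d]$, so \eqref{eq:peak2} applies to $(x,\sigma)$. If $d(x')\ge d/10$, it applies to $(x',\sigma)$ too. Corollary \ref{cor:two} would then give $\delta(\sigma)\succeq_\sigma1$, contrary to \eqref{eq:delta}. Therefore
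\[
|x'-x|\le1.02\,d(x),\qquad d(x')<d(x)/10.
\]
Also $d(x')<|x'|/2$, because $|x'|\ge0.98d$.

Repeating this step, we obtain peaks $x_j$ with $d(x_j)\le10^{-j}d$ and
\[
|x_j-x|\le1.02\cdot\tfrac{10}9\,d<0.6|x|.
\]
They remain in a compact set that avoids the origin, while $\mu(x_j)\le d(x_j)/L\to0$. This contradicts the continuity and positivity of $\mu$.
\end{proof}

\begin{lemma}\label{lem:bounds}
For all small $r$,
\begin{equation}\label{eq:lower}
\omega(0,r)\succeq_r1.
\end{equation}
For all $y\neq0$ near the origin,
\begin{equation}\label{eq:upper}
u(y)\le CU(|y|),\qquad|y||\nabla u(y)|\le Cu(y).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $r$ is not regular for $0$. Then $\mu(y)\le|y|/K$ for some $y$ with $r/2\le|y|\le2r$. By \eqref{eq:doubling} there is a peak $x$ with $|x-y|\le|y|/50$. We have $B_{|x|/4}(x)\subset B_{3r}$ and $|x|\ge0.49r$. Thus \eqref{eq:spread} and Lemma \ref{lem:peak} give
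\[
\ell(0,r)\ge\ell(0,3r)\ge c\,\ell(x,|x|/4)\succeq_rU(r).
\]
Let $Z$ be the closure, in a small interval $(0,r_0]$, of the set of radii that are not regular for $0$ or satisfy $\omega(0,r)\ge\eta$. By the above and by continuity, \eqref{eq:lower} holds on $Z$.

The set $Z$ accumulates at $0$. Otherwise we could let $\rho\to0$ in \eqref{eq:barrier}, using $\theta+2\e<n-2$, and get $u(y)\le C|y|^{-\e}$. Since $\e\alpha\le1$, this gives $f(u(y))\le C|y|^{-3/2}$. The Newtonian potential of $f(u)\mathbf 1_{B_{1/2}}$ would then be bounded, and so would $u$ near the origin.

By \eqref{eq:poh}, $P(0,\cdot)$ is monotone. Hence we can choose $r_2\in Z$ such that it does not change sign on $(0,r_2]$. On that interval $|P(0,\cdot)|$ is monotone, and its variation between two radii is the integral of $G^*$ over the corresponding annulus. Each component of $(0,r_2)\setminus Z$ is an interval $(\rho,\sigma)$ with both endpoints in $Z$. By continuity, all radii in $[\rho,\sigma]$ are regular for $0$ and satisfy $\omega(0,r)\le\eta$. Lemma \ref{lem:neck} applies, through (a) if $|P(0,\cdot)|$ is nondecreasing and through (b) if it is nonincreasing. Its constants do not depend on the component, so \eqref{eq:lower} is proved.

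Lemma \ref{lem:bump} with $r_-=0$ now gives $\Theta(0,\sigma)\succeq_\sigma1$ for all small $\sigma$. If $x$ is a peak near the origin, then Lemma \ref{lem:peak} gives $\Theta(x,|x|)\succeq_{|x|}1$. Together these contradict Corollary \ref{cor:two} and \eqref{eq:delta}. So there are no peaks near the origin, and \eqref{eq:doubling} shows that $\mu(y)>|y|/K$ there. Hence $u(y)\le U(|y|/K)\le CU(|y|)$. Moreover, every small radius is regular for $0$, and the gradient bound follows from \eqref{eq:harnack}.
\end{proof}

\section{Asymptotic Symmetry and the Exact Profile}\label{sec:profile}

We keep the assumptions of Section \ref{sec:bounds}. By \eqref{eq:lower}, $u(x)\to\infty$ as $x\to0$. Let $\bar u(r)$ be the mean of $u$ over $\p B_r$. A second use of Lemma \ref{lem:force} shows that $u$ is asymptotically radial.

\begin{lemma}\label{lem:sym}
We have
\[
\log\frac{\max_{\p B_r}u}{\min_{\p B_r}u}\preceq_r\delta(r)^{\frac1{n(n+1)}}.
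\]
In particular $u(x)=(1+o(1))\bar u(|x|)$. If $\alpha<p_*$, then $u(x)=(1+O(|x|^\gamma))\bar u(|x|)$ for some $\gamma>0$.
\end{lemma}

\begin{proof}
Fix $e\in\Ss^{n-1}$, write $\delta=\delta(r)$, and put $s=r\delta^{1/n}$. Note that $s=o(r)$ and $\lambda(s)\le C\lambda(r)$. By \eqref{eq:upper}, there is $C_1\ge1$ such that $u\le C_1U(\rho)$ on $\{\rho\le|y|\le\frac12\}$ for all small $\rho$. Set
\[
E_1=\{(y,\tau)\in\Omega:y\in B_{2r},\ \tau>\ell(0,2r),\ m_e(y,\tau)>s\}.
\]
By \eqref{eq:lower} and \eqref{eq:U}, there is $R\ge2r$ with $R\preceq_rr$ and $C_1U(R)<\ell(0,2r)$. The segments of $E_1$ lie in $B_R$.

Next let $\tau_0=C_1U(s/2)$. By Lemma \ref{lem:bump} there is $s'\succeq_ss$ with $\ell(0,s')\ge2\tau_0$. The segments of $E_2=(B_{s'}\setminus\{0\})\times(\tau_0,2\tau_0)$ lie in $B_{s/2}$, and
\[
\nu(E_2)\ge c(s')^nf(\tau_0)\succeq_rs^{n-2}U(r).
\]
Lemma \ref{lem:force} with $a=s/2$ therefore gives
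\[
\nu(E_1)\preceq_r\frac{r^n}{s^{n-1}U(r)}=\delta^{1/n}r^nf(U(r)).
\]

Let $y^s$ be the reflection of $y$ in the hyperplane $\{y\cdot e=s\}$. If $y\in B_{2r}$ and $y\cdot e>s$, then $y^s\in B_{2r}$. If also $u(y^s)<\tau<u(y)$, then $I_e(y,\tau)$ contains $y$ but not $y^s$. Its midpoint thus satisfies $m_e(y,\tau)>s$, and $(y,\tau)\in E_1$. With $\Phi=f(u)/f(U(r))$, we conclude that
\begin{equation}\label{eq:L1}
r^{-n}\int_{B_{2r}\cap\{y\cdot e>s\}}\big(\Phi(y)-\Phi(y^s)\big)_+\,dy\preceq_r\delta^{1/n},
\end{equation}
uniformly in $e$.

By \eqref{eq:upper}, $\Phi$ is Lipschitz with constant $C_2/r$ on the shell $\{r/2\le|y|\le2r\}$. Let $y_1$ and $y_2$ be a maximum point and a minimum point of $u$ on $\p B_r$. We may assume that $D=\Phi(y_1)-\Phi(y_2)>0$. Take
\[
e=\frac{y_1-y_2}{|y_1-y_2|},\qquad\rho=\frac{Dr}{16C_2}.
\]
Then $y_1\cdot e=\frac12|y_1-y_2|\ge8\rho$, and so $\rho\le r/8$. If $\rho\le s$, then $D\le C\delta^{1/n}$. If $\rho>s$, every $y\in B_\rho(y_1)$ satisfies $y\cdot e>s$ and $|y^s-y_2|\le\rho+2s\le3\rho$. Hence $\Phi(y)-\Phi(y^s)\ge\frac34D$ in this ball, and \eqref{eq:L1} yields $D^{n+1}\preceq_r\delta^{1/n}$. In both cases $D\preceq_r\delta^{\frac1{n(n+1)}}$.

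Finally, $V$ is increasing on $[s_0,\infty)$, and $\Phi(y_2)\succeq_r1$ by \eqref{eq:lower}. Thus
\[
\log\frac{u(y_1)}{u(y_2)}\le\log\frac{\Phi(y_1)}{\Phi(y_2)}\le\frac D{\Phi(y_2)}\preceq_rD.
\]
The remaining assertions follow from \eqref{eq:delta} and the sentence preceding it.
\end{proof}

\begin{lemma}\label{lem:noncrit}
If $\alpha\ne p_S$, then $u(x)/U(|x|)\to b^{\frac1{\alpha-1}}$ as $x\to0$.
\end{lemma}

\begin{proof}
Here Lemma \ref{lem:bounds} says that $cU(|x|)\le u(x)\le CU(|x|)$. Given $r_j\to0$, the functions $v_j(y)=u(r_jy)/U(r_j)$ solve
\[
-\Delta v_j=\frac{f(U(r_j)v_j)}{f(U(r_j))}.
\]
By (f1) and elliptic estimates, a subsequence converges in $C^1_{loc}(\R^n\setminus\{0\})$ to a solution $v$ of $-\Delta v=v^\alpha$ with $c\le|y|^\theta v(y)\le C$. It is radial by Lemma \ref{lem:sym}. So $\psi(t)=e^{-\theta t}v(e^{-t})$ satisfies $c\le\psi\le C$ and $|\psi'|\le C$, together with
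\[
\psi''+(2\theta-n+2)\psi'-b\psi+\psi^\alpha=0\quad\text{in }\R.
\]
The energy $\frac12\psi'^2-\frac b2\psi^2+\frac1{\alpha+1}\psi^{\alpha+1}$ is bounded, and its derivative is $-(2\theta-n+2)\psi'^2$. Since $2\theta\ne n-2$, we get $\psi'\in L^2(\R)$. Every $C^1_{loc}$ limit of translates of $\psi$ at $\pm\infty$ is therefore a positive constant solution, that is, $b^{1/(\alpha-1)}$. The monotone energy has the same limit at both ends, so $\psi\equiv b^{1/(\alpha-1)}$. As the sequence $r_j$ was arbitrary, the lemma follows.
\end{proof}

When $\alpha=p_S$, the limiting equation has periodic orbits and a homoclinic orbit. We exclude them with the help of the lower bound \eqref{eq:lower}.

\begin{lemma}\label{lem:crit}
If $\alpha=p_S$, then \eqref{eq:profile} holds with $A$ given by \eqref{eq:A}.
\end{lemma}

\begin{proof}
Now $\theta=\frac{n-2}2$ and $A^{\alpha-1}=\theta^{2-\beta}$. Put
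\[
k=\frac\beta{\alpha-1}\ne0,\qquad t=\log\frac1r,\qquad\psi(t)=r^\theta t^k\bar u(r).
\]
By Lemma \ref{lem:sym}, it suffices to prove that $\psi(t)\to A$. Since $U(r)$ is comparable to $r^{-\theta}t^{-k}$, Lemma \ref{lem:bounds} gives
\begin{equation}\label{eq:psib}
ct^{-N}\le\psi\le C,\qquad|\psi'|\le C\psi.
\end{equation}
By Lemma \ref{lem:sym}, the mean of $f(u)$ over $\p B_r$ is $(1+O(e^{-\gamma t}))f(\bar u(r))$. Averaging \eqref{eq:f} therefore yields
\begin{equation}\label{eq:ode}
\psi''-\frac{2k}t\psi'-\theta^2\psi+\zeta^\beta\psi^\alpha=O(t^{-2})\psi,\qquad
\zeta=\theta+\frac{\log\psi-k\log t}t.
\end{equation}
By \eqref{eq:psib}, $|\log\psi|\le C\log t$, and so
\[
\zeta^\beta=\theta^\beta+\beta\theta^{\beta-1}\frac{\log\psi-k\log t}t+O\Big(\frac{\log^2t}{t^2}\Big).
\]

Let $W(\xi)=-\frac{\theta^2}2\xi^2+\frac{\theta^\beta}{\alpha+1}\xi^{\alpha+1}$. Its only positive critical point is $A$, which is its unique minimum point on $[0,\infty)$. The bounded function $Q=\frac12\psi'^2+W(\psi)$ satisfies
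\[
Q'=\frac{2k}t\psi'^2-\frac{\beta\theta^{\beta-1}}t\Big(\int_0^\psi\xi^\alpha\log\xi\,d\xi\Big)'
+\frac{k\beta\theta^{\beta-1}\log t}{(\alpha+1)t}(\psi^{\alpha+1})'+O\Big(\frac{\log^2t}{t^2}\Big).
\]
The last three terms have convergent integrals at infinity; for the first two of them, integrate by parts and use that $\psi$ is bounded. Since $k\ne0$, it follows that
\begin{equation}\label{eq:finite}
\int^\infty\frac{\psi'(t)^2}t\,dt<\infty,
\end{equation}
and that $Q(t)$ has a limit $Q_\infty\ge W(A)$. If $Q_\infty=W(A)$, then $\psi\to A$. Suppose instead that $Q_\infty>W(A)$.

By \eqref{eq:psib} and \eqref{eq:ode}, there is $c_0>0$ such that $\psi''\ge\frac{\theta^2}4\psi$ whenever $t$ is large and $\psi(t)\le c_0$. Put $C_3=4(N+1)/\theta$, with $N$ as in \eqref{eq:psib}. If $\psi\le c_0$ throughout $[t,t+C_3\log t]$, then comparison with a hyperbolic cosine gives $\psi\le2c_0t^{-N-1}$ at the midpoint. For large $t$ this contradicts \eqref{eq:psib}. So every such interval contains a point $t'$ with $\psi(t')\ge c_0$.

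At all large points $t'$ with $\psi(t')\ge c_0$ we have $\int_{t'}^{t'+1}\psi'^2\ge c$. Otherwise, a sequence of translates of $\psi$ would converge in $C^1([0,1])$ to a positive constant solution of $\psi''+W'(\psi)=0$. This constant is $A$, which would force $Q_\infty=W(A)$.

Take $t_1$ large and set $t_{j+1}=t_j+C_3\log t_j+1$. Then $t_j=O(j\log j)$, and
\[
\int_{t_1}^\infty\frac{\psi'(t)^2}t\,dt\ge c\sum_j\frac1{t_{j+1}}=\infty.
\]
This contradicts \eqref{eq:finite}.
\end{proof}

The two theorems now follow.

\begin{proof}[Proof of Theorem \ref{th2}]
Suppose that $u$ is unbounded near the origin. Then $u(x)\to\infty$ by Lemma \ref{lem:bounds}. If $\alpha\ne p_S$, Lemma \ref{lem:noncrit} and (f1) give
\[
|x|^2V(u(x))=\frac{V(u(x))}{V(U(|x|))}\to b.
\]
If $\alpha=p_S$, Lemma \ref{lem:crit} gives $|x|^2V(u(x))\to A^{\alpha-1}\theta^\beta=b$. This is \eqref{eq:limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
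If $\beta\ge0$, then $f(s)=s^\alpha|\log s|^\beta$ satisfies the hypotheses of Theorem \ref{th2}. If $\beta<0$, a classical solution cannot take the value $1$, so either $u<1$ everywhere or $u>1$ everywhere. In the first case (i) holds. In the second, the minimum principle gives $u\ge m>1$ in $B_{9/10}\setminus\{0\}$, and we redefine $f$ to be $f(m)$ on $[0,m]$. The new function satisfies the hypotheses of Theorem \ref{th2}, whose proof uses the equation only in $B_{9/10}\setminus\{0\}$.

Thus a singular solution satisfies $u(x)\to\infty$ and
\[
|x|^2u(x)^{\alpha-1}(\log u(x))^\beta\to b.
\]
Taking logarithms, we get $\log u(x)=(\theta+o(1))\log\frac1{|x|}$. Substituting this back gives \eqref{eq:profile} with $A^{\alpha-1}=b\,\theta^{-\beta}$, which is \eqref{eq:A}.
\end{proof}

\end{document}
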